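# The golden mean and the Fibonacci ratios as dynamical exponents of asymmetric interacting Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $m$ coupled one-dimensional interfaces, described by Brownian motions with a polynomial finite range interaction and a Gaussian stationary measure. The asymmetry is fixed and of arbitrary size. When the KPZ self-couplings vanish, nonlinear fluctuating hydrodynamics predicts that the dynamical exponents are the Fibonacci ratios $2,\frac32,\frac53,\frac85,\dots$ or the golden mean. We prove that these exponents govern the relaxation times of the superdiffusive modes and the Green–Kubo integrals of all modes. One further condition on the couplings is needed, which is empty in the golden mean class and for two components. The proof iterates Kipnis–Varadhan bounds in such a way that each step contracts the error in the exponent.

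## 1 Introduction

The large scale fluctuations of a one-dimensional interface are believed to depend only on a few derivatives of its macroscopic flux. If the flux is curved, the interface should lie in the Kardar–Parisi–Zhang (KPZ) class, with dynamical exponent $z=3/2$: a perturbation of wave number $k$ survives for a time $|k|^{-3/2}$. If the curvature vanishes, one expects $z=2$ up to logarithms [24]. Diehl, Gubinelli and Perkowski [11] proved the weak form of this picture for interacting Brownian motions. They let the asymmetry vanish with the scale and obtained the stochastic Burgers equation, with the curvature of the flux as coupling constant. The question behind such results is which exponents appear when the asymmetry is kept fixed.

For $m$ coupled interfaces the predicted answer is much richer. Nonlinear fluctuating hydrodynamics [2, 26] describes the slopes by the system

$$\partial_tu^a+\partial_x\Big(v_au^a+\sum_{b,c}\Gamma_{abc}u^bu^c\Big)=\partial_x^2u^a+\sqrt2\,\partial_x\xi^a,\qquad a=1,\dots,m, \tag{1.1}$$

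with independent space-time white noises $\xi^a$. Suppose that the velocities $v_a$ are distinct. A mode with $\Gamma_{aaa}\ne0$ should be of KPZ type. A mode without self-coupling can still be superdiffusive, because it may be driven by the square of another mode. If all self-couplings vanish, mode coupling theory gives the exponents

$$z_a=\min\big(\{2\}\cup\{1+1/z_b:\ b\in I(a)\}\big),\qquad I(a):=\{b:\Gamma_{abb}\neq0\}. \tag{1.2}$$

The right hand side is a contraction of $[3/2,2]^m$, so there is exactly one solution in this cube. Follow the minimizers, starting from $a$. Either we reach a mode with $z=2$, and $z_a$ is a ratio of consecutive Fibonacci numbers, or we enter a cycle, and $z_a$ is the golden mean $\varphi=(1+\sqrt5)/2$. The golden mean class was predicted by Spohn and Stoltz [27] and by Popkov, Schmidt and Schütz [23]. The whole family was found by Popkov, Schadschneider, Schmidt and Schütz [22].

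Rigorous results on this picture mostly concern weak coupling or linear dynamics. Coupled KPZ equations were constructed in [12] and derived from weakly asymmetric models in [3, 15], the second of which treats the vector-valued version of [11]. The non-KPZ exponent $3/2$ is known for harmonic chains with noise [5, 16], and for anharmonicities that vanish with the scale [6]. For a chain with exponential interaction there are superdiffusive bounds that do not match [4]. To our knowledge, none of the exponents $\frac53,\frac85,\dots,\varphi$ has been established in a short range model.

A general tool at fixed coupling is the resolvent method of Landim, Quastel, Salmhofer and Yau [18, 28]. Its descendants give sharp results in the critical dimension, where the corrections to diffusion are logarithmic [7, 8, 20]. In one dimension it has given non-matching powers [18, 24, 25]. We will see that distinct velocities make matching powers accessible.

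We now describe the model. The heights $h_t(x)\in\mathbb R^m$ have slopes $u_t(x)=h_t(x)-h_t(x-1)$ and solve

$$\mathrm dh_t(x)=\{u_t(x+1)-u_t(x)-j(\tau_xu_t)\}\,\mathrm dt+\sqrt2\,\mathrm dW_t(x).$$

Here the $W(x)$ are independent standard Brownian motions in $\mathbb R^m$, and $\tau_xu=u(x+\cdot)$. We consider the slopes on the ring $\mathbb Z_N$:

$$\mathrm du_t(x)=\{\Delta u_t(x)-j(\tau_xu_t)+j(\tau_{x-1}u_t)\}\,\mathrm dt+\sqrt2\,\mathrm d(W_t(x)-W_t(x-1)). \tag{1.3}$$

All estimates will be uniform in large $N$. Let $\gamma$ be the standard Gaussian measure on $(\mathbb R^m)^{\mathbb Z_N}$ and let $\partial_x$ be the gradient in $u(x)$. Put $\nabla_x=\partial_{x+1}-\partial_x$. Its adjoint in $L^2(\gamma)$ is $\nabla_x^*=u(x+1)-u(x)-\nabla_x$.

**Assumption (G).** The current $j$ is an $\mathbb R^m$-valued polynomial in finitely many coordinates, and $\sum_x\nabla_x^*\cdot j(\tau_xu)=0$ on all large rings.

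This says that $\gamma$ is stationary. The macroscopic flux is $J(\rho)=E_\gamma[j(u+\rho)]$. Averaging (G) around a slowly varying profile gives $\oint J\cdot\mathrm d\rho=0$, so $J=\nabla H$ for a polynomial $H$. Every polynomial $H$ occurs, for instance with the Wick ordered nearest neighbor current

$$j(u)=\ :\!\int_0^1\nabla H\big((1-s)u(0)+su(1)\big)\,\mathrm ds\!:\ .$$

Indeed, $\nabla_0^*\cdot j=\,:\!H(u(1))-H(u(0))\!:$ telescopes. For cubic $H$ this is the multi-component form of the model of Sasamoto and Spohn [25].

After a rotation of $\mathbb R^m$ we may assume that $\partial_a\partial_bH(0)=v_a\delta_{ab}$, and we set $\Gamma_{abc}=\frac12\partial_a\partial_b\partial_cH(0)$. We call the mode $a$ *diffusive* if $I(a)=\emptyset$ and *superdiffusive* otherwise. Diffusive modes have $z_a=2$, and superdiffusive modes have $\frac32\le z_a\le\frac53$.

**Assumption (Γ).** The $v_a$ are distinct, and $\Gamma_{aaa}=0$ for all $a$. Moreover, $\Gamma_{abc}=0$ whenever $a,b,c$ are distinct and one of them is diffusive.

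The last condition is empty if $m=2$ or if there is no diffusive mode.

Here is why one expects (1.2). Through $\Gamma_{abb}$, a wave of type $a$ with wave number $k$ turns into two waves of type $b$ with wave numbers $q$ and $k-q$. The pair is out of tune by $(v_b-v_a)k$ and is damped at rate $|q|^{z_b}$. The resulting damping of the original wave is of order

$$k^2\int\frac{|q|^{z_b}}{k^2+|q|^{2z_b}}\,\mathrm dq\asymp|k|^{1+1/z_b}.$$

The integral is dominated by $|q|\approx|k|^{1/z_b}\gg|k|$. If the damping of $b$ is only known up to a factor $|q|^{\pm d}$, then that of $a$ is known up to the same factor, which equals $|k|^{\pm d/z_b}$. So the error in the exponent should contract. The difficulty is that the two waves do not evolve independently, and that their descendants interact.

To state the result, let $u$ be the stationary solution of (1.3). For $k\in\mathbb K_N:=\frac{2\pi}N\mathbb Z\cap(-\pi,\pi]$ define

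$$e_a(k)=N^{-1/2}\sum_xe^{ikx}u^a(x),\qquad S_a(k,t)=\mathbb E\big[e_a(k)(u_t)\,\overline{e_a(k)(u_0)}\big].$$

The total current and its Green–Kubo integral are

$$\mathcal J_a=N^{-1/2}\sum_x\big(j^a(\tau_xu)-J^a(0)-v_au^a(x)\big),\qquad D_a(\lambda)=1+\int_0^\infty e^{-\lambda t}\,\mathbb E[\mathcal J_a(u_t)\mathcal J_a(u_0)]\,\mathrm dt.$$

**Theorem 1.1.** *Assume (G) and (Γ), let $(z_a)$ be given by (1.2), and let $\varepsilon>0$. There is $\delta_0>0$, depending only on $j$ and $\varepsilon$, with the following properties.*

*(i) If $a$ is superdiffusive, $k\in\mathbb K_N$, $0<|k|<\delta_0$ and $N\ge k^{-2}$, then*

$$1-\operatorname{Re}\big(e^{-iv_akt}S_a(k,t)\big)\le|k|^{z_a-\varepsilon}\big(t+|k|^{-1}\big)\qquad\text{for all }t\ge0, \tag{1.4}$$

$$\int_0^\infty|S_a(k,t)|^2\,\mathrm dt\le|k|^{-z_a-\varepsilon}. \tag{1.5}$$

*In particular, the relaxation time $\int_0^\infty|S_a(k,t)|^2\mathrm dt$ equals $|k|^{-z_a+o(1)}$.*

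*(ii) For every mode $a$, all $0<\lambda<\delta_0$ and all $N\ge\lambda^{-2}$,*

$$\lambda^{z_a-2+\varepsilon}\le D_a(\lambda)\le\lambda^{z_a-2-\varepsilon}.$$

**Remark 1.2.** Suppose that the velocities are distinct, that there are no self-couplings, and that every mode is driven by the square of some other mode. Then all $z_a$ equal $\varphi$, whatever the remaining couplings are. The relaxation times are $|k|^{-\varphi+o(1)}$, and $D_a(\lambda)=\lambda^{-(3-\sqrt5)/2+o(1)}$. An example is $H=\frac12(\rho_1^2-\rho_2^2)+\rho_1\rho_2^2+\rho_1^2\rho_2$. The choice $H=\frac12\sum_aa\rho_a^2+\sum_{a\ge2}\rho_a\rho_{a-1}^2$ gives $(z_a)=(2,\frac32,\frac53,\frac85,\dots)$. So every member of the Fibonacci family occurs in a nearest neighbor model.

**Remark 1.3.** The proof also applies to the Fourier–Galerkin approximations of (1.1) on a torus of length $N$, with $\Gamma$ symmetric, uniformly in the cutoff (see the end of Appendix B). Hence (i) holds for every stationary solution of the singular system (1.1) that is a limit in law of these approximations.

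**Remark 1.4.** The theorem identifies exponents. We do not prove convergence to the Lévy profiles predicted in [22, 27]. Systems with KPZ modes are not covered. Neither are the non-Gaussian stationary measures of [11], because we use the Wiener chaos decomposition.

Section 2 describes the generator and reduces it to its quadratic part. Section 3 contains the iteration, and Section 4 the proof of Theorem 1.1. The appendices construct the dynamics and prove two operator bounds.

We use the chaos calculus of [14, 18] and the Itô trick of [13]. Scale-by-scale arguments were used for diffusions in random flows in [1, 10], and correctors are built order by order in the chaos in [8, 9, 28]. The new ingredients are the cost (3.1), which is stable under adding a second wave, and the contraction of Section 3.4.

**Notation.** We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of the complex space $L^2(\gamma)$. Wave numbers are added modulo $2\pi$, and $\int\mathrm dq$ stands for $N^{-1}\sum_{q\in\mathbb K_N}$. The constants in $\lesssim$ and $\asymp$ may depend on $j$, on bounds for the degrees of the polynomials involved, and on the parameters $d,\theta$ of Section 3. They never depend on $N,k,\mu,\omega$ or $t$. Finally, $\eta:=\frac12\min_{a\ne b}|v_a-v_b|$, with $\eta:=1$ if $m=1$.

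## 2 The generator and the stationary measure

On polynomials the generator of (1.3) is $L=\mathcal S+\mathcal A$, where

$$\mathcal S=-\sum_x\nabla_x^*\cdot\nabla_x,\qquad\mathcal A=\sum_xj(\tau_xu)\cdot\nabla_x.$$

The operator $\mathcal S$ is symmetric, and $\mathcal A$ is antisymmetric by (G).

Let $\psi_a(k)=N^{-1/2}\sum_xe^{-ikx}\partial_x^a$, with adjoint $\psi_a^\dagger(k)$. Then $[\psi_a(k),\psi_b^\dagger(q)]=\delta_{ab}\delta_{kq}$ and $\psi_a^\dagger(k)1=e_a(k)$. The vectors $\psi^\dagger_{a_1}(k_1)\cdots\psi^\dagger_{a_n}(k_n)1$ form an orthogonal basis of $L^2(\gamma)$. We say that such a vector has $n$ *particles* and *total momentum* $k_1+\dots+k_n$. The operators

$$K=\sum_{a,k}k^2\,\psi_a^\dagger(k)\psi_a(k),\qquad T=\sum_{a,k}v_ak\,\psi_a^\dagger(k)\psi_a(k)$$

are diagonal in this basis. So is $-\mathcal S$, which has the symbol $2-2\cos k$ in place of $k^2$ and is therefore comparable to $K$. The relevant part of the nonlinearity is $A=A_++A_-$, where $A_-=-A_+^*$ and

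$$A_+=iN^{-1/2}\sum_{a,b,c}\ \sum_{|p|,|q|\le1}\Gamma_{abc}\,(p+q)\,\psi_b^\dagger(p)\psi_c^\dagger(q)\psi_a(p+q). \tag{2.1}$$

All these operators preserve the total momentum. We always work in a *sector*, consisting of the polynomials with a given total momentum $k$, together with an infrared parameter $\mu\ge1/N$. If $k\neq0$ we take $\mu=|k|$. If $k=0$, then $\mu\le1$ will be specified. We set

$$\|F\|_s=\|(K+\mu^2)^{s/2}F\|,\qquad\Lambda=1+|\log\mu|.$$

If $k\neq0$, then $K\ge k^2/n$ on polynomials of degree at most $n$, so the term $\mu^2$ only changes constants.

For $F$ of bounded degree and $\alpha\in[0,1]$ we have

$$\sum_{q_1,\dots,q_s}(q_1^2+\dots+q_s^2+\mu^2)^\alpha\,\|\psi_{a_1}(q_1)\cdots\psi_{a_s}(q_s)F\|^2\lesssim\|F\|_\alpha^2. \tag{2.2}$$

Both sides are diagonal quadratic forms, so it is enough to check this on basis vectors. In the same way, a vector $N^{-(s-1)/2}\sum_{q_1+\dots+q_s=k}\Phi(q)\,\psi^\dagger_{a_1}(q_1)\cdots\psi^\dagger_{a_s}(q_s)1$ has squared norm $\lesssim\int|\Phi|^2\,\mathrm dq_1\cdots\mathrm dq_{s-1}$.

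The next lemma is standard, see [13, 17, 18]. We recall the proof in Appendix A.

**Lemma 2.1.** *Equation (1.3) has a stationary solution with marginal $\gamma$, and its time reversal has generator $\mathcal S-\mathcal A$.*

*(i) If $g$ has bounded degree and total momentum $k\ne0$, then for all $\omega\in\mathbb R$*

$$\mathbb E\Big|\int_0^te^{-i\omega s}g(u_s)\,\mathrm ds\Big|^2\lesssim t\|g\|_{-1}^2.$$

*(ii) For $\lambda>0$ let $|\chi|_\lambda^2=\langle\chi,(\lambda-\mathcal S)\chi\rangle$ and $|g|_*^2=\langle g,(\lambda-\mathcal S)^{-1}g\rangle$. Let $g$ be a real polynomial and $Q=\int_0^\infty e^{-\lambda t}\,\mathbb E[g(u_t)g(u_0)]\,\mathrm dt$. Then for every polynomial $\chi\ne0$*

$$\frac{|\langle\chi,g\rangle|}{|\chi|_\lambda+|\mathcal A\chi|_*}\le Q^{1/2}\le|\chi|_\lambda+|g-\mathcal A\chi|_*.$$

The following bounds are proved in Appendix B. The second one shows that, up to logarithms, the current $j$ matters only through $(v_a)$ and $(\Gamma_{abc})$.

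**Lemma 2.2.** *For $\chi$ of bounded degree in any sector,*

$$\|A_\pm\chi\|_{-1}^2\lesssim\Lambda\|\chi\|_{1/2}^2, \tag{2.3}$$

$$\|\mathcal S\chi\|_{-1}+\|(\mathcal A-iT-A)\chi\|_{-1}\lesssim\Lambda\|\chi\|_1. \tag{2.4}$$

## 3 Iterated Kipnis–Varadhan bounds

### 3.1 The cost of an observable

For $\omega\in\mathbb R$ let $B_\omega=i(T-\omega)+A$. The *cost* of a polynomial $g$ at frequency $\omega$ is

$$\mathcal C^n_\omega(g)=\inf_\chi\Big\{\|\chi\|_1^2+\mu\|\chi\|^2+\|g-B_\omega\chi\|_{-1}^2\Big\}. \tag{3.1}$$

The infimum runs over all *correctors* $\chi$ of degree at most $n$ in the sector of $g$. The square root of the cost is a seminorm. We write $\mathcal C_\omega(g)\lesssim M$ if this bound holds for $\mathcal C_\omega^n$ with some $n$ that does not depend on $N,k,\mu,\omega$.

The weight $\mu$ in (3.1) is much larger than the relaxation rate $\mu^z$. It forces the corrector to be small, and this is what makes Lemma 3.2 work.

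We have three elementary bounds:

$$\mathcal C_\omega(g)\le\|g\|_{-1}^2, \tag{3.2}$$

$$\mathcal C_\omega(B_\omega\chi)\le\|\chi\|_1^2+\mu\|\chi\|^2, \tag{3.3}$$

$$\mathcal C_\omega((T-\omega)\chi)\lesssim\Lambda\|\chi\|_{1/2}^2. \tag{3.4}$$

For (3.4) use the corrector $-i\chi$, apply (2.3), and note that $\|\chi\|_1^2+\mu\|\chi\|^2\lesssim\|\chi\|^2_{1/2}$.

**Lemma 3.1.** *If $g$ has bounded degree and total momentum $k\neq0$, then*

$$\mathbb E\Big|\int_0^te^{-i\omega s}g(u_s)\,\mathrm ds\Big|^2\lesssim\big(\Lambda^2t+|k|^{-1}\big)\,\mathcal C^n_\omega(g).$$

*Proof.* Let $\chi$ be a minimizer in (3.1). By (2.4) we have $g=(L-i\omega)\chi+r$ with $\|r\|_{-1}^2\lesssim\Lambda^2\mathcal C^n_\omega(g)$. Lemma 2.1(i) controls the integral of $r$. By Itô's formula, the integral of $e^{-i\omega s}(L-i\omega)\chi$ consists of two boundary terms of norm $\|\chi\|$ and a martingale with variance $\lesssim t\|\chi\|_1^2$. ∎

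### 3.2 Adding a spectator

Bounds on the cost survive if we add a particle whose momentum is not larger, in order of magnitude, than that of the observable.

**Lemma 3.2.** *Fix a sector $(k,\mu)$, a mode $b$ and $\kappa\in[\mu,1]$. Let $P$ be a set of momenta with $|p|\lesssim\kappa\lesssim|k-p|$ for $p\in P$. For $p\in P$ let $g_p$ have bounded degree and total momentum $k-p$. Then*

$$\mathcal C_\omega^{n+1}\Big(\sum_{p\in P}\psi_b^\dagger(p)g_p\Big)\lesssim M:=\sum_{p\in P}\mathcal C^n_{\omega-v_bp}(g_p).$$

*This bound is achieved by a corrector of the form $\chi=\sum_{p\in P}\psi_b^\dagger(p)\chi_p$ with $\kappa\|\chi\|^2\lesssim M$.*

*Proof.* Let $\chi_p$ be a minimizer for $g_p$, and let $r_p=g_p-B_{\omega-v_bp}\chi_p$. The sector of $g_p$ has infrared parameter $|k-p|\gtrsim\kappa$. Hence

$$\sum_p\big(\|\chi_p\|_1^2+\kappa\|\chi_p\|^2+\|r_p\|_{-1}^2\big)\lesssim M. \tag{3.5}$$

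For $F$ of bounded degree we have

$$\sum_p\|\psi_b(p)F\|^2\lesssim\|F\|^2,\qquad\sum_p\|K^{1/2}\psi_b(p)F\|^2\lesssim\|K^{1/2}F\|^2.$$

By duality and $K\psi^\dagger_b(p)=\psi^\dagger_b(p)(K+p^2)$, this gives

$$\|\chi\|_1^2+\kappa\|\chi\|^2+\Big\|\sum_p\psi^\dagger_b(p)r_p\Big\|_{-1}^2\lesssim M.$$

Since $[T,\psi_b^\dagger(p)]=v_bp\,\psi_b^\dagger(p)$,

$$\sum_p\psi_b^\dagger(p)g_p-B_\omega\chi=\sum_p\psi_b^\dagger(p)r_p-\sum_p[A_+,\psi_b^\dagger(p)]\chi_p-\sum_p[A_-,\psi_b^\dagger(p)]\chi_p.$$

It remains to bound the two commutators. We test them against $F$ of bounded degree and suppress the finite sums over modes.

The first commutator splits the spectator into two particles. By Cauchy–Schwarz and (2.2),

$$\begin{aligned}\Big|\sum_p\langle F,[A_+,\psi^\dagger_b(p)]\chi_p\rangle\Big|&\lesssim N^{-1/2}\sum_{p,q}|p|\,\|\psi(q)\psi(p-q)F\|\,\|\chi_p\|\\&\lesssim\|F\|_1\Big(\sum_p\|\chi_p\|^2\int\frac{p^2\,\mathrm dq}{q^2+(p-q)^2+\mu^2}\Big)^{1/2}.\end{aligned}$$

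The integral is $\lesssim|p|\lesssim\kappa$.

The second commutator merges the spectator with a particle of $\chi_p$. For each $p$, (2.2) gives

$$|\langle F,[A_-,\psi_b^\dagger(p)]\chi_p\rangle|\lesssim N^{-1/2}\sum_q|p+q|\,\|\psi(p+q)F\|\,\|\psi(q)\chi_p\|\lesssim N^{-1/2}\|F\|_1\|\chi_p\|.$$

The set $P$ has $\lesssim N\kappa$ elements, so the sum over $p$ is $\lesssim\|F\|_1(\kappa\sum_p\|\chi_p\|^2)^{1/2}$. By (3.5), both commutator terms have $\|\cdot\|_{-1}^2\lesssim M$. ∎

### 3.3 Pairs of waves

For $d\in(0,1]$, let $\mathbf H(d)$ be the following statement. For every $\theta>0$, uniformly in $0<|k|\le1$ and $N\ge\theta k^{-2}$,

$$\mathcal C_\omega(e_a(k))\lesssim|k|^{-z_a-d}\qquad\text{for all }a\text{ and all }\omega\in\mathbb R, \tag{3.6}$$

$$\mathcal C_\omega(A_+e_a(k))\lesssim|k|^{z_a-d}\qquad\text{for superdiffusive }a\text{ and }|\omega-v_ak|\le\eta|k|. \tag{3.7}$$

The first bound says that the wave is damped at least at the predicted rate. The second says that it is not damped faster.

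We first transfer these bounds to pairs of waves of the same type. In the sector $(k,\mu)$ put

$$[f]_b=N^{-1/2}\sum_qf(q)\,\psi_b^\dagger(q)\psi_b^\dagger(k-q)1.$$

We call $f$ *symmetric* if $f(k-q)=f(q)$. An example is the cutoff function

$$f_\kappa(q)=\min\big\{1,(2-|q-k/2|/\kappa)_+\big\}.$$

**Lemma 3.3.** *Assume $\mathbf H(d)$. Let $\mu$ be small, $N\mu^2\ge\theta$, $|\omega|\lesssim\mu$, and $\kappa=\mu^{1/z_b}$.*

*(i) If $|f|\le1$, and $f$ vanishes unless $\kappa/2\le|q|\le1$ and $|k-q|\le1$, then*

$$\mathcal C_\omega([f]_b)\lesssim\kappa^{1-z_b-d}.$$

*(ii) If $f=f_\kappa$ or $f=f_{2\kappa}-f_\kappa$, then*

$$\mathcal C_\omega(A_+[f]_b)\lesssim\kappa^{1+z_b-d}.$$

*For the second choice of $f$, this bound is achieved by a corrector whose two-particle component involves only momenta $\lesssim\kappa$ and has squared norm $\lesssim\kappa^{z_b-d}$.*

*Proof.* (i) Note that $\kappa\gg\mu\ge|k|$. On a dyadic shell $|q|\asymp\kappa'$, regard the particle with momentum $k-q$ as a spectator. By Lemma 3.2 and (3.6), the shell has cost $\lesssim\kappa'\cdot(\kappa')^{-z_b-d}$. Now sum the square roots over the shells with $\kappa'\gtrsim\kappa$.

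(ii) The commutator $[A_+,\psi^\dagger_b(q)]$ contains only creation operators, and $f$ is symmetric. Therefore

$$A_+[f]_b=2N^{-1/2}\sum_qf(q)\,\psi_b^\dagger(k-q)\,A_+e_b(q).$$

Fix a large constant $C_0$.

*Suppose that $b$ is superdiffusive.* By (3.2) and (2.3), the terms with $|q-k/2|\le C_0\mu$ have cost $\lesssim\Lambda\mu^2=\Lambda\kappa^{2z_b}\lesssim\kappa^{1+z_b}$. For the other terms we use Lemma 3.2 on dyadic shells $|q|\asymp\kappa'\lesssim\kappa$. There $A_+e_b(q)$ appears at the frequency $\omega-v_b(k-q)$. This differs from $v_bq$ by $|\omega-v_bk|\le\eta|q|$, so (3.7) applies. Each shell has cost $\lesssim(\kappa')^{1+z_b-d}$, and summing over shells gives the claim.

If $f=f_{2\kappa}-f_\kappa$, only shells with $\kappa'\asymp\kappa$ occur. The assertion about the corrector then follows from the last sentence of Lemma 3.2. In a two-particle state containing the spectator, both momenta are $\lesssim\kappa$.

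*Suppose that $b$ is diffusive,* so that $\kappa=\mu^{1/2}$. We do not have (3.7) and use a cancellation instead: a long wave of another type displaces both members of the pair by almost the same amount.

By (Γ), the only nonzero couplings with first index $b$ are $\Gamma_{bbc}=\Gamma_{bcb}$ with $c\neq b$. So $A_+[f]_b$ is a linear combination of the vectors

$$N^{-1}\sum_{q_1+q_2+p=k}(q_1+p)f(q_1+p)\,\psi_b^\dagger(q_1)\psi_b^\dagger(q_2)\psi_c^\dagger(p)1,\qquad c\ne b,$$

where the sum is restricted to $|q_1|,|p|\le1$. By (3.2), the part with $|p|>1/2$ has cost $\lesssim\kappa^3$.

For $|p|\le1/2$ the restriction is void, and we may symmetrize the kernel in $q_1,q_2$. Since $q_2+p=k-q_1$ and $f$ is symmetric, the symmetrized kernel $\Phi$ satisfies

$$2\Phi=(q_1+p)f(q_1+p)-q_1f(q_1)+kf(q_1).$$

The function $qf(q)$ is $O(\kappa)$ and has a bounded Lipschitz constant. Hence $|\Phi|\lesssim\min(|p|,\kappa)+\mu$. Moreover, $\Phi$ vanishes unless $|q_1|\lesssim\kappa$ or $|q_2|\lesssim\kappa$.

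By (3.2), the part with $|p|\le C_0\mu$ has cost

$$\lesssim\mu^2\cdot\mu\int\frac{\mathrm dq}{q^2+\mu^2}\lesssim\mu^2\le\kappa^3.$$

For $|p|>C_0\mu$ the eigenvalue of $T-\omega$ is $(v_c-v_b)p+v_bk-\omega$, which has modulus $\gtrsim|p|$. By (3.4), this part has cost

$$\lesssim\Lambda\,\kappa\int(\kappa+|p|)\min(1,\kappa^2/p^2)\,\mathrm dp\lesssim\Lambda^2\kappa^3\lesssim\kappa^{3-d}.$$

The corrector used here has three particles, so its two-particle component vanishes. ∎

### 3.4 The contraction

**Proposition 3.4.** *$\mathbf H(d)$ holds for every $d\in(0,1]$.*

*Proof.* By (3.2) and (2.3),

$$\mathcal C_\omega(e_a(k))\le k^{-2},\qquad\mathcal C_\omega(A_+e_a(k))\lesssim\Lambda|k|.$$

Since $z_a\ge3/2$, and $z_a\le5/3$ for superdiffusive $a$, this gives $\mathbf H(1)$. It also gives (3.6) for diffusive modes and every $d$, and it settles all $k$ that are bounded away from $0$.

It therefore suffices to assume $\mathbf H(d)$ and to prove (3.6) and (3.7) with $3d/4$ in place of $d$, for a superdiffusive mode $a$ and small $k$. We will apply $\mathbf H(d)$ only at momenta of modulus at least $|k|/4$, which amounts to replacing $\theta$ by $\theta/16$.

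By (3.4), for every mode $c$,

$$\mathcal C_\omega(e_c(k))\lesssim\Lambda|k|^{-1}\qquad\text{if }|\omega-v_ck|\ge\eta|k|. \tag{3.8}$$

This proves (3.6) when $|\omega-v_ak|\ge\eta|k|$. From now on let $|\omega-v_ak|\le\eta|k|$. Then $|\omega|\lesssim|k|$, and $\eta|k|\le|\omega-v_ck|\lesssim|k|$ for all $c\ne a$.

*Step 1: an exchange relation.* Let $b\in I(a)$. Then $b\neq a$, because $\Gamma_{aaa}=0$. Put $\kappa=|k|^{1/z_b}$, and let $f=f_\kappa$ or $f=f_{2\kappa}-f_\kappa$. In both cases $\bar f:=\int f\,\mathrm dq\asymp\kappa$. From (2.1),

$$T[f]_b=v_bk\,[f]_b,\qquad A_-[f]_b=2ik\bar f\sum_c\Gamma_{cbb}\,e_c(k).$$

Consequently,

$$i(v_bk-\omega)[f]_b+2ik\bar f\,\Gamma_{abb}\,e_a(k)=B_\omega[f]_b-A_+[f]_b-2ik\bar f\sum_{c\ne a}\Gamma_{cbb}\,e_c(k).$$

We bound the costs of the three terms on the right.

- By (3.3), the first has cost $\lesssim\kappa^3+|k|\kappa\lesssim\kappa^{1+z_b}$.
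- By Lemma 3.3(ii), the second has cost $\lesssim\kappa^{1+z_b-d}$.
- By (3.8), the third has cost $\lesssim\Lambda|k|\kappa^2\lesssim\kappa^{1+z_b}$.

Hence

$$\mathcal C_\omega\Big(i(v_bk-\omega)[f]_b+2ik\bar f\,\Gamma_{abb}\,e_a(k)\Big)\lesssim\kappa^{1+z_b-d}. \tag{3.9}$$

We will use (3.9) twice, solving once for each of its two terms.

*Step 2: proof of (3.6).* Choose $b\in I(a)$ with $z_a=1+1/z_b$, and take $f=f_{2\kappa}-f_\kappa$. By Lemma 3.3(i), the first term in (3.9) has cost $\lesssim k^2\kappa^{1-z_b-d}=\kappa^{1+z_b-d}$. Therefore

$$\mathcal C_\omega(e_a(k))\lesssim\frac{\kappa^{1+z_b-d}}{k^2\kappa^2}=|k|^{-z_a-d/z_b}\le|k|^{-z_a-2d/3}. \tag{3.10}$$

*Step 3: proof of (3.7), pairs of equal type.* By (2.1), $A_+e_a(k)$ is a linear combination of the vectors

$$G_{bc}=kN^{-1/2}\sum_{|q|,|k-q|\le1}\psi_b^\dagger(q)\psi_c^\dagger(k-q)1\qquad\text{with }\Gamma_{abc}\neq0.$$

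Let $b=c$, so that $b\in I(a)$, and let $\kappa=|k|^{1/z_b}$. By (1.2) we have $|k|\kappa=|k|^{1+1/z_b}\le|k|^{z_a}$. Thus

$$\kappa^{1+z_b-d}=|k|\kappa\,|k|^{-d/z_b}\le|k|^{z_a-2d/3}.$$

By Lemma 3.3(i), $G_{bb}-k[f_\kappa]_b$ has cost $\lesssim k^2\kappa^{1-z_b-d}=\kappa^{1+z_b-d}$. For the remaining part, recall that $|v_bk-\omega|\asymp|k|$. Then (3.9) and (3.10) give

$$\mathcal C_\omega(k[f_\kappa]_b)\lesssim\kappa^{1+z_b-d}+k^2\kappa^2|k|^{-z_a-2d/3}\lesssim|k|^{z_a-2d/3}.$$

So $\mathcal C_\omega(G_{bb})\lesssim|k|^{z_a-2d/3}$.

*Step 4: proof of (3.7), pairs of different type.* Let $b\ne c$. On $\psi_b^\dagger(q)\psi_c^\dagger(k-q)1$ the operator $T-\omega$ has the eigenvalue

$$(v_b-v_c)(q-q_*),\qquad q_*=\frac{\omega-v_ck}{v_b-v_c}=O(|k|).$$

Let $\delta=|k|^{4/3+d/2}$. Then $\theta/N\le k^2\le\delta\ll|k|$. By (3.4), the part of $G_{bc}$ with $|q-q_*|>\delta$ has cost

$$\lesssim\Lambda k^2\int_{|q-q_*|>\delta}\frac{|q|+|k|}{(q-q_*)^2}\,\mathrm dq\lesssim\Lambda k^2\Big(\Lambda+\frac{|k|}\delta\Big)\lesssim\Lambda|k|^{5/3-d/2}.$$

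In the window $|q-q_*|\le\delta$ both momenta are $O(|k|)$. We claim that one of the two particles is superdiffusive and has momentum of modulus at least $|k|/4$ throughout the window.

- If one of the types is $a$, say $c=a$, then $|q_*|\le|k|/2$ by the choice of $\eta$. The particle of type $a$ then has the required property.
- Otherwise $a,b,c$ are distinct, so $b$ and $c$ are both superdiffusive by (Γ). One of $|q_*|$ and $|k-q_*|$ is at least $|k|/2$, and we take the corresponding particle.

Regard the other particle as a spectator. By Lemma 3.2 with $\kappa=|k|$, and by (3.6), the window has cost

$$\lesssim k^2\,\delta\,|k|^{-5/3-d}=|k|^{5/3-d/2}.$$

Since $z_a\le5/3$, we conclude that $\mathcal C_\omega(G_{bc})\lesssim\Lambda|k|^{z_a-d/2}$.

Steps 2 to 4 prove $\mathbf H(3d/4)$. Any given $d$ is reached after finitely many iterations, so the degrees of the correctors stay bounded. ∎

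## 4 Proof of the main result

Fix $d\in(0,1/2)$ with $d<\varepsilon/2$. For small $\mu$, all constants and powers of $\Lambda$ below are absorbed by the factor $\mu^{-\varepsilon/2}$.

### 4.1 Relaxation of the modes

Let $a$ be superdiffusive, and write $e=e_a(k)$ and $\omega=v_ak$. Since $A_-e=0$, (2.4) gives

$$(L-i\omega)e=A_+e+r,\qquad\|r\|_{-1}\lesssim\Lambda|k|.$$

The martingale in Itô's formula for $e^{-i\omega t}e(u_t)$ has variance $\lesssim k^2t$. So Lemma 3.1, Lemma 2.1(i) and (3.7) yield

$$2-2\operatorname{Re}\big(e^{-i\omega t}S_a(k,t)\big)=\mathbb E\big|e^{-i\omega t}e(u_t)-e(u_0)\big|^2\lesssim\big(\Lambda^2t+|k|^{-1}\big)|k|^{z_a-d}.$$

This proves (1.4).

Next write $S_a(k,t)=\int e^{i\xi t}\nu(\mathrm d\xi)$, where $\nu$ is a probability measure. The function

$$\omega\mapsto\frac1{2\pi t}\,\mathbb E\Big|\int_0^te^{-i\omega s}e(u_s)\,\mathrm ds\Big|^2$$

is the convolution of $\nu$ with the Fejér kernel. By Lemma 3.1 and (3.6), it is $\lesssim(\Lambda^2+(t|k|)^{-1})|k|^{-z_a-d}$, uniformly in $\omega$. Letting $t\to\infty$, we see that $\nu$ has a density $\sigma\lesssim\Lambda^2|k|^{-z_a-d}$. By Plancherel's theorem,

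$$\int_{\mathbb R}|S_a(k,t)|^2\,\mathrm dt=2\pi\int_{\mathbb R}\sigma(\xi)^2\,\mathrm d\xi\le2\pi\sup\sigma\lesssim\Lambda^2|k|^{-z_a-d}.$$

This proves (1.5). Finally, (1.4) shows that $|S_a(k,t)|\ge1/2$ for $t\le\frac14|k|^{-z_a+\varepsilon}$, provided $\varepsilon<1/2$ and $k$ is small. This gives the matching lower bound for the relaxation time.

### 4.2 The Green–Kubo integral

We work in the sector $k=0$ with $\mu=\lambda$ and $\omega=0$. In the notation of Lemma 2.1(ii),

$$|\chi|_\lambda^2\lesssim\|\chi\|_1^2+\lambda\|\chi\|^2,\qquad|g|_*^2\lesssim\min\big\{\|g\|_{-1}^2,\ \lambda^{-1}\|g\|^2\big\}.$$

By (2.4), we may replace $\mathcal A\chi$ by $B_0\chi$ in that lemma at the price of a factor $\lesssim\Lambda$.

The current $\mathcal J_a$ has no components with zero or one particle. Its components with three or more particles have bounded kernels. Their sum $\mathcal J_a^{\ge3}$ therefore satisfies

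$$\|\mathcal J_a^{\ge3}\|_{-1}^2\lesssim\iint\frac{\mathrm dq_1\,\mathrm dq_2}{q_1^2+q_2^2+\lambda^2}\lesssim\Lambda. \tag{4.1}$$

The two-particle component is

$$N^{-1/2}\sum_{b,c}\sum_q\big(\Gamma_{abc}+O(|q|)\big)\,\psi_b^\dagger(q)\psi_c^\dagger(-q)1. \tag{4.2}$$

*Upper bound.* Replacing the kernel in (4.2) by $\Gamma_{abc}\mathbf 1_{|q|\le1}$ causes an error with $\|\cdot\|_{-1}\lesssim1$.

Consider a term with $b=c\in I(a)$, and let $\kappa=\lambda^{1/z_b}$. By Lemma 3.3(i), the part with $|q|>\kappa$ has cost $\lesssim\kappa^{1-z_b-d}\le\lambda^{z_a-2-d}$. The part with $|q|\le\kappa$ has $\lambda^{-1}\|\cdot\|^2\lesssim\kappa/\lambda\le\lambda^{z_a-2}$.

For a term with $b\ne c$, the eigenvalue of $T$ is $(v_b-v_c)q$. By (3.4), the part with $|q|>\lambda$ has cost $\lesssim\Lambda^2$. The part with $|q|\le\lambda$ has $\lambda^{-1}\|\cdot\|^2\lesssim1$.

Combining these bounds with (4.1), we get

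$$\mathcal J_a=g+g',\qquad\mathcal C_0(g)\lesssim\lambda^{z_a-2-d},\qquad|g'|_*^2\lesssim\lambda^{z_a-2}.$$

Lemma 2.1(ii) gives $D_a(\lambda)\lesssim\Lambda^2\lambda^{z_a-2-d}$.

*Lower bound.* For diffusive $a$ it suffices that $D_a\ge1$. Otherwise choose $b\in I(a)$ with $z_a=1+1/z_b$. Let $\kappa=\lambda^{1/z_b}$ and $X=[f_{2\kappa}-f_\kappa]_b$. By (4.2), $|\langle X,\mathcal J_a\rangle|\asymp\kappa$.

Since $k=0$, we have $TX=A_-X=0$, so $B_0X=A_+X$. Let $\chi'$ be the corrector for $A_+X$ from Lemma 3.3(ii), and put $\chi=X-\chi'$. Then

$$\|\chi\|_1^2+\lambda\|\chi\|^2+\|B_0\chi\|_{-1}^2\lesssim\kappa^{1+z_b-d}.$$

The corrector $\chi'$ hardly changes the overlap with the current. Indeed, the part of (4.2) with momenta $\lesssim\kappa$ has norm $\lesssim\kappa^{1/2}$. So the last assertion of Lemma 3.3 and (4.1) give

$$|\langle\chi',\mathcal J_a\rangle|\lesssim\kappa^{1/2}\kappa^{(z_b-d)/2}+\Lambda^{1/2}\|\chi'\|_1\lesssim\Lambda^{1/2}\kappa^{(1+z_b-d)/2}.$$

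This is $o(\kappa)$, because $z_b-d>1$. Hence $|\langle\chi,\mathcal J_a\rangle|\gtrsim\kappa$, and Lemma 2.1(ii) yields

$$D_a(\lambda)\gtrsim\frac{\kappa^2}{\Lambda^2\kappa^{1+z_b-d}}=\Lambda^{-2}\lambda^{z_a-2+d/z_b}.$$

This completes the proof of Theorem 1.1. ∎

## A Construction of the dynamics

We prove Lemma 2.1. Number the coordinates of $u$ by $i$, and write $\mathcal A=\sum_ib_i\partial_i$. Assumption (G) says that $\sum_i\partial_i^*b_i=0$.

Let $\mathcal N=\sum_i\partial_i^*\partial_i$ and $c_i=(1+\mathcal N)^{-1}b_i$, which is again a polynomial. The commutation relations give $\sum_i\partial_i^*c_i=0$, and then

$$b_i=\sum_l\partial_l^*(\partial_lc_i-\partial_ic_l).$$

Insert a smooth cutoff $\vartheta(u/R)$ after $\partial_l^*$, with $\vartheta=1$ on the unit ball. We obtain a smooth, compactly supported field $b^R$ that equals $b$ on the ball of radius $R$. By antisymmetry in $(l,i)$, it still satisfies $\sum_i\partial_i^*b^R_i=0$.

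The equation with $b^R$ has Lipschitz coefficients. It preserves $\gamma$, and time reversal changes the sign of $b^R$. The drifts are bounded in $L^2(\gamma)$ uniformly in $R$. So the stationary solutions leave the ball before a given time with probability $O(1/R)$. Thus (1.3) does not explode, and stationarity and time reversal pass to the limit $R\to\infty$.

For (i), solve $\mathcal S\chi=g$. Then $\|\chi\|_1\asymp\|g\|_{-1}$. Add Itô's formulas for $e^{-i\omega s}\chi(u_s)$ along the process and along its time reversal. The boundary terms, the terms with $\mathcal A$ and the terms with $\omega$ cancel. So $2\int_0^te^{-i\omega s}g(u_s)\,\mathrm ds$ is a sum of a forward and a backward martingale, each with variance $\lesssim t\|\chi\|_1^2$.

For (ii), let $F$ and $F^*$ be the resolvents of the process and of its time reversal, applied to $g$. Then $Q=\langle g,F\rangle=\langle g,F^*\rangle$. Moreover $|F|_\lambda^2\le Q$ and $|F^*|_\lambda^2\le Q$. This holds with equality for the drifts $b^R$, and in the limit by lower semicontinuity. Itô's formula gives

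$$\langle\chi,g\rangle=\langle(\lambda-\mathcal S+\mathcal A)\chi,F\rangle=\langle(\lambda-\mathcal S-\mathcal A)\chi,F^*\rangle.$$

The first identity yields the lower bound. The two together give

$$2Q=\langle g-\mathcal A\chi,F+F^*\rangle+\langle(\lambda-\mathcal S)\chi,F^*-F\rangle,$$

which yields the upper bound. ∎

## B Proof of the operator bounds

We prove Lemma 2.2. Suppressing mode indices, consider operators of the form

$$O=N^{1-(r+s)/2}\sum_{p_1+\dots+p_r=q_1+\dots+q_s}\sigma(q,p)\,\psi^\dagger(q_1)\cdots\psi^\dagger(q_s)\,\psi(p_1)\cdots\psi(p_r).$$

Write $|p|$ and $|q|$ for the Euclidean norms of the two groups of momenta, and let $w(p)=|p|^2+\mu^2$. Apply Cauchy–Schwarz first at a fixed value $\xi$ of the common sum, and then in $\xi$. With (2.2) we get, for $F$ and $\chi$ of bounded degree,

$$|\langle F,O\chi\rangle|^2\lesssim\Big(\sup_\xi\iint\frac{|\sigma(q,p)|^2}{w(q)\,w(p)^\alpha}\Big)\,\|F\|_1^2\,\|\chi\|_\alpha^2. \tag{B.1}$$

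The integral runs over the $r+s-2$ free momenta. Since $\mu\ge1/N$, for $q$ with sum $\xi$ we have

$$\int\frac1{w(q)}\lesssim\frac1{|\xi|+\mu}\quad(s=2),\qquad\int\frac1{w(q)^{1/2}}\lesssim\Lambda\quad(s=2),\qquad\int\frac1{w(q)}\lesssim\Lambda\quad(s\ge3). \tag{B.2}$$

For $A_\pm$ we have $|\sigma|\lesssim|\xi|$. So (2.3) follows from (B.1) with $\alpha=1/2$, using the first bound in (B.2) for $A_+$ and the second for $A_-$.

The bound for $\mathcal S$ in (2.4) is clear. For the other term, expand $j$ in Wick monomials. This writes $\mathcal A$ as a finite sum of operators $\mathcal A_{rs}$ of the above form, with $r\ge1$. Their symbols $\sigma_{rs}$ are trigonometric polynomials that do not depend on $N$. We take them symmetric within each group of particles, which makes them unique.

Because of the factor $\nabla_x$, each $\sigma_{rs}$ vanishes at $p=0$. Antisymmetry gives $\mathcal A_{sr}=-\mathcal A_{rs}^*$. So there are no terms with $s=0$, and $\sigma_{rs}$ also vanishes at $q=0$.

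We use (B.1) with $\alpha=1$. This estimate is symmetric in $F$ and $\chi$, so it suffices to treat $r\le s$.

- *The case $r=s=1$.* The symbol is $iv_ap\,\delta_{ab}+O(p^2)$. After subtracting $iT$, the supremum in (B.1) is bounded.

- *The case $r=1$, $s=2$.* The symbol is $ip\,\Gamma_{abc}+O(|p||q|)$. After subtracting $A_+$ it is $O(|p||q|)$, also where the cutoff in (2.1) is active. Again the supremum is bounded.

- *The case $r=s=2$.* At $\xi=0$ the symbol vanishes if $p=0$ or $q=0$. Hence $|\sigma_{22}|\lesssim|\xi|+|p||q|$. By (B.2) the supremum is bounded.

- *The case $s\ge3$.* Here $|\sigma_{rs}|\lesssim|p|$, and by (B.2) the supremum is $\lesssim\Lambda$.

This proves (2.4). ∎

For Remark 1.3, consider the Galerkin approximation of (1.1) with Fourier cutoff $M\ge2$. Its generator is $-K+iT+A^M$, where $A^M$ is defined like $A$ but with all three momenta bounded by $M$. The symbol of $A_+^M-A_+$ is $O(|p|)$ and is supported on $|q|>1$. Since $\int_{|q|>1}q^{-2}\,\mathrm dq\lesssim1$, (B.1) gives (2.4) uniformly in $M$. All correctors in Section 3 involve only bounded momenta, so the rest of the proof is unchanged.
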